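# COMPETITIVE EROSION WITH POINT SOURCES: THE LIMITING INTERFACE AND ITS WIDTH

Claude

*Autonomous unpublished manuscript*

In competitive erosion, blue and red random walkers are released in turn from two sources, and each captures the first vertex of the other color that it meets. We prove an inequality, valid on every finite connected graph, that compares the stationary coloring with a level set of the electric potential between the sources. It yields Propp's conformal invariance conjecture with single-vertex sources, and the analogous statement in every bounded Lipschitz domain in $\mathbb{R}^d$, $d\ge2$. With high probability, no vertex at a macroscopic distance from the limiting interface has the wrong color. We also show that the mean square width of the interface on a cylinder of side $n$ is of order $\log n$ in dimension two and is bounded in higher dimensions.

**1. Introduction.** Competitive erosion is a random interface model proposed by Propp and analyzed in [8] and [10] (see [9] for a variant on the line). Informally, it runs as follows. Every vertex of a finite graph is blue or red. A random walker leaves a blue source, and the first red vertex that it meets turns blue. A second walker then leaves a red source, and the first blue vertex that it meets turns red. This round is repeated forever, and it preserves the number of vertices of each color. Propp conjectured that on a fine lattice in a simply connected planar domain, with sources at two boundary points, the colors separate along a conformally invariant curve. In a disc, this curve should be a circular arc orthogonal to the boundary. More generally, the level set heuristic of [8] predicts that the interface is a level set of the potential $g$ created by a unit current between the sources.

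Two cases are known. Ganguly, Levine, Peres and Propp [8] treated the $n\times n$ cylinder, with the sources spread uniformly over its two ends. They proved that the interface is flat up to an error $o(n)$ and asked for the order of its fluctuations. Ganguly and Peres [10] proved conformal invariance for smooth simply connected planar domains. Their sources are spread over small discs, whose radius is sent to zero only after the mesh, and their conclusion allows a small fraction of the vertices to have the wrong color. To our knowledge, point sources, higher dimensions, rough or multiply connected domains, and the size of the fluctuations have remained open.

We address all of these by means of one estimate. Let $S$ be the blue set, let $S_*$ be the set of the same size on which $g$ is largest, and let $\ell$ be the smallest value of $g$ on $S_*$. On any finite connected graph, for any sources and any stationary law,

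$$E\sum_{x\in S\triangle S_*}|g(x)-\ell|\le\frac12\max_{x,y}R_{xy},\tag{1.1}$$

where $R_{xy}$ is the effective resistance between $x$ and $y$. In a lattice domain of diameter $n$, the gradient of $g$ has order $n^{1-d}$ and the interface has area of order $n^{d-1}$. The left side of (1.1) therefore measures the mean square displacement of the interface in lattice units. The right side has order $\log n$ for $d=2$ and is bounded for $d\ge3$.

We deduce the scaling limit for point sources in every bounded Lipschitz domain, and we show that (1.1) has the correct order on the two-dimensional cylinder. We do not determine the largest deviation of the interface, which is known to be at most logarithmic for the one-color model, internal DLA [1, 13]. Nor do we identify the law of the fluctuations.

The method comes from the work of Burdzy and Quastel [3] on annihilating–branching particles. They gave opposite signs to two species and observed that the signed field obeys a linear equation, up to a martingale, in which the unknown interface does not appear. They studied this equation in the basis of Neumann eigenfunctions and used conservation of mass to control the one remaining scalar. We apply this idea to the signed occupation density of the two walkers. Summing the squared Fourier coefficients of the coloring, with weights equal to the inverse eigenvalues, gives a Lyapunov function. Conservation of mass removes the constant mode, and the terms that depend on the shape of the interface all have a favorable sign.

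The resulting norm is the discrete $H^{-1}$ norm. Its use for monotone equations of Stefan type goes back to Brezis [2], and it is also a tool in hydrodynamic limits (see, e.g., [7]). The proofs in [8] and [10] use instead the linear functional $\sum_{x\in S}g(x)$, whose drift has to be estimated from the geometry of $S$.

**2. Preliminaries.** This section contains the potential theory that we need. The erosion process does not appear until Section 3.

Let $V$ be the vertex set of a finite connected graph. Write

$$\Delta f(x)=\sum_{y\sim x}(f(y)-f(x)),\qquad\langle f,f'\rangle=\sum_{x\in V}f(x)f'(x),\qquad\mathcal E(f,f')=\langle-\Delta f,f'\rangle.$$

We identify measures on $V$ with functions. Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of $-\Delta$, with orthonormal eigenfunctions $\phi_j$. For $\zeta$ with sum zero, put

$$\|\zeta\|_*^2=\sum_{j\ge1}\lambda_j^{-1}\langle\zeta,\phi_j\rangle^2,$$

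and let $\langle\cdot,\cdot\rangle_*$ be the associated inner product. Then

$$\langle\zeta,-\Delta f\rangle_*=\langle\zeta,f\rangle,\qquad|\langle\zeta,f\rangle|\le\|\zeta\|_*\,\mathcal E(f,f)^{1/2},\qquad\|\mathbf 1_x-\mathbf 1_y\|_*^2=R_{xy}.\tag{2.1}$$

See [15] for the basic facts on electrical networks. Throughout, $R$ denotes an upper bound for $\max_{x,y}R_{xy}$.

Let $A$ be a proper subset of $V$. Start a simple random walk from a law $\mu$ and stop it at the first time, possibly zero, at which it is outside $A$. Let $\nu$ be the law of its final position. Let $h_{A,\mu}(x)$ be the expected number of visits to $x$ strictly before stopping, divided by the degree of $x$. Counting arrivals at a vertex and departures from it gives

$$h_{A,\mu}\ge0,\qquad h_{A,\mu}=0\text{ off }A,\qquad\Delta h_{A,\mu}=\nu-\mu.\tag{2.2}$$

For a walk started at $x$, the value at $x$ is the resistance between $x$ and $V\setminus A$. The Markov property therefore gives

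$$h_{A,\mu}(x)\le R\cdot P_\mu(\text{the walk visits }x\text{ before leaving }A).\tag{2.3}$$

Now let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected open set with Lipschitz boundary. We say that subgraphs of $\mathbb Z^d$, with vertex sets $V_n$, *approximate* $\Omega$ if the following hold for some $K$ and all large $n$.

(A1) Every vertex is within distance $K$ of $n\Omega$. The graph contains all vertices and edges of $\mathbb Z^d$ that lie in $n\Omega$ at distance more than $K$ from its boundary.

(A2) The graph distance between any $x,y\in V_n$ is at most $K|x-y|$.

For example, one may take the lattice points whose open unit cube meets $n\Omega$. If $\Omega$ is a box or has a $C^1$ boundary, one may take $\mathbb Z^d\cap n\Omega$. For $x\in V_n$, let $\hat x$ be a point of $\overline\Omega$ nearest to $x/n$.

We will also consider the cylinders $V_n=(\mathbb Z/n\mathbb Z)^{d-1}\times\{1,\dots,n\}$, on which $|x-y|$ means graph distance. Positive constants $c,C$ may change from line to line and never depend on $n$. Put

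$$r_n=\log n\quad(d=2),\qquad r_n=1\quad(d\ge3).$$

Let $q_t(x,y)$ be the transition function of the continuous time walk with generator $\Delta$.

LEMMA 2.1. *Suppose that the graphs approximate $\Omega$ or are cylinders. Then $\lambda_1\ge cn^{-2}$, and one can take $R=Cr_n$. For some $\gamma>0$, and with $\bar t=\min(\max(t,1),n^2)$,*

$$q_t(x,y)\le C\bar t^{\,-d/2}e^{-c|x-y|/\sqrt{\bar t}},\tag{2.4}$$

$$|q_t(x,y)-q_t(x',y)|\le C\bar t^{\,-d/2}\big(|x-x'|/\sqrt{\bar t}\big)^\gamma,\tag{2.5}$$

$$q_t(x,y)\ge ct^{-d/2}\qquad\text{if }1+|x-y|^2\le t\le n^2.\tag{2.6}$$

*For $1\le t\le n^2$, the probability that the walk moves a distance $\rho$ from its starting point by time $t$ is at most $Ce^{-c\rho/\sqrt t}$.*

PROOF. For $1\le\rho\le n$, a ball $B_\rho$ of radius $\rho$ has between $c\rho^d$ and $C\rho^d$ vertices. For every $\rho\ge1$ we have the Poincaré inequality

$$\min_{b\in\mathbb R}\sum_{x\in B_\rho}(f(x)-b)^2\le C\rho^2\sum_{x,y\in B_{C\rho},\,x\sim y}(f(x)-f(y))^2.\tag{2.7}$$

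This is classical for cylinders. For domains we use the discretization argument of [5]. Choose a partition of unity $(\chi_x)_{x\in V_n}$ on $n\Omega$, with uniformly bounded gradients and with $\chi_x$ supported within distance $C$ of $x$. Put $F=\sum_xf(x)\chi_x$. By (A2), if $z\in n\Omega$ and $|z-x|\le K+1$, then $|\nabla F(z)|^2+|F(z)-f(x)|^2$ is at most $C$ times the sum of the squared increments of $f$ over the edges within distance $C$ of $z$. Each vertex has a part of $n\Omega$ of volume at least $c$ within distance $K+1$. Thus (2.7) follows from the scale invariant Poincaré inequality for balls in a Lipschitz domain. Taking $\rho=Cn$ gives the bound on $\lambda_1$.

Delmotte [6] proved that, on graphs of bounded degree, volume doubling and (2.7) imply two-sided Gaussian bounds and Hölder continuity for the heat kernel. The constants depend only on those in the hypotheses. (To apply this to a finite graph, one may take its product with $\mathbb Z$.) These estimates contain (2.4)–(2.6). The exit estimate follows by summing (2.4) and applying the strong Markov property at the exit time.

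By (2.4) and the spectral gap,

$$\big|q_t(x,y)-|V_n|^{-1}\big|\le Cn^{-d}e^{-ct/n^2},\qquad t\ge n^2.\tag{2.8}$$

Define $N_n(x,y)=\int_0^\infty(q_t(x,y)-|V_n|^{-1})\,dt$. Let $\kappa(r)=r^{2-d}$ for $d\ge3$ and $\kappa(r)=\max(\log(1/r),0)$ for $d=2$. Integrating (2.4), (2.6) and (2.8), we obtain

$$c\,\kappa\Big(\frac{1+|x-y|}n\Big)-C\le n^{d-2}N_n(x,y)\le C\kappa\Big(\frac{1+|x-y|}n\Big)+C.\tag{2.9}$$

Since $R_{xy}=N_n(x,x)+N_n(y,y)-2N_n(x,y)$, the bound on $R$ follows. □

Let $N(z,z')$ be the Neumann function of $\Omega$. It is continuous off the diagonal of $\overline\Omega\times\overline\Omega$ and is characterized as follows. For continuous $\psi$ with average $\bar\psi$, the function $\int_\Omega N(\cdot,z')\psi(z')\,dz'$ is the mean zero weak solution in $H^1(\Omega)$ of the Neumann problem $-\Delta u=\psi-\bar\psi$.

Fix distinct points $z_1,z_2\in\overline\Omega$ and put

$$g=N(\cdot,z_1)-N(\cdot,z_2).$$

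For $i=1,2$, let $\mu_{i,n}$ be probability measures on $V_n$ whose supports, scaled by $1/n$, shrink to $z_i$. They may be point masses. Let $g_n$ be the mean zero solution of $-\Delta g_n=\mu_{1,n}-\mu_{2,n}$. Write $[\,\cdot\,]_M$ for truncation to $[-M,M]$. A convergence result of the following kind was proved for smooth planar domains in [11].

LEMMA 2.2. *Suppose that the graphs approximate $\Omega$. The function $g$ is continuous from $\overline\Omega$ to $[-\infty,\infty]$, with $g(z_1)=\infty$ and $g(z_2)=-\infty$, and it is harmonic in $\Omega\setminus\{z_1,z_2\}$. For every $M$,*

$$\max_{x\in V_n}\big|[n^{d-2}g_n(x)]_M-[g(\hat x)]_M\big|\to0.\tag{2.10}$$

*Moreover, $n^{d-1}(g_n(x+e_i)-g_n(x))-\partial_ig(x/n)\to0$ uniformly for $x/n$ in compact subsets of $\Omega\setminus\{z_1,z_2\}$.*

PROOF. Split the integral defining $N_n$ at the times $\delta n^2$ and $n^2/\delta$. Apply (2.4), (2.5) and (2.8) to the three pieces, and let $\delta\to0$. This shows that the functions $n^{d-2}N_n$ are asymptotically equicontinuous in $(\hat x,\hat y)$ away from the diagonal. Every subsequence therefore has a further subsequence along which they converge, uniformly away from the diagonal, to a continuous function $\widetilde N$.

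Let $\psi$ be continuous on $\overline\Omega$, and put $u_n(x)=n^{-2}\sum_yN_n(x,y)\psi(\hat y)$. By (2.9), $u_n$ converges uniformly to $u=\int\widetilde N(\cdot,z')\psi(z')\,dz'$, which has mean zero. If $\bar\psi_n$ is the average of $\psi(\hat y)$ over $V_n$, then

$$n^{2-d}\mathcal E(u_n,f)=n^{-d}\sum_x(\psi(\hat x)-\bar\psi_n)f(x)\qquad\text{for every }f.\tag{2.11}$$

Taking $f=u_n$ shows that $n^{2-d}\mathcal E(u_n,u_n)\le C$. Hence $u\in H^1(\Omega)$, and the rescaled discrete gradients of $u_n$ converge weakly to $\nabla u$ on compact subsets of $\Omega$.

Now take $f(x)=\chi(x/n)$, with $\chi$ smooth on $\mathbb R^d$. By the Cauchy–Schwarz inequality, the edges within distance $\delta n$ of the boundary contribute $O(\sqrt\delta)$ to the left side of (2.11). In the limit we obtain $\int\nabla u\cdot\nabla\chi=\int(\psi-\bar\psi)\chi$. Such functions $\chi$ are dense in $H^1(\Omega)$, so $\widetilde N=N$.

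We have $g_n(x)=\sum_yN_n(x,y)(\mu_{1,n}-\mu_{2,n})(y)$. It follows that $n^{d-2}g_n$ converges uniformly to $g$ away from $z_1$ and $z_2$. The bounds (2.9) give the behavior near these points and complete the proof of (2.10). Harmonicity and the convergence of gradients follow from the interior difference estimates for discrete harmonic functions [14, Chapter 6]. □

**3. Main results.** We now define the process. Fix a finite connected graph, two probability measures $\mu_1,\mu_2$ on $V$, and an integer $1\le k<|V|$. The state $S_t$, $t=0,1,2,\dots$, is a subset of $V$ with $k$ elements. Its vertices are blue and the others are red.

Given $S_t=S$, run a simple random walk from $\mu_1$, the *blue walker*, and let $X$ be the first vertex outside $S$ that it visits. Then run an independent walk from $\mu_2$, the *red walker*, and let $Y$ be the first vertex of $S\cup\{X\}$ that it visits. Starting points count as visits. Set

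$$S_{t+1}=(S\cup\{X\})\setminus\{Y\}.$$

All statements about stationarity below hold for every stationary law of this chain.

Let $g$ solve $-\Delta g=\mu_1-\mu_2$. Let $S_*$ consist of $k$ vertices at which $g$ is largest, with ties broken arbitrarily, and let $\ell=\min_{S_*}g$. Define

$$D(S)=\sum_{x\in S\triangle S_*}|g(x)-\ell|.$$

On graphs approximating $\Omega$, we write $g_n$ and $\ell_n$ for these discrete objects and reserve $g$ and $\ell$ for their limits. The function $g$ of Lemma 2.2 is harmonic and nonconstant, so its level sets have measure zero. It is also continuous and takes every real value. Thus, for $\alpha\in(0,1)$, there is a unique $\ell$ with $|\{g>\ell\}|=\alpha|\Omega|$.

THEOREM 3.1. *Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz domain. Consider competitive erosion on graphs approximating $\Omega$, with sources shrinking to distinct points $z_1,z_2\in\overline\Omega$ and with $k/|V_n|\to\alpha\in(0,1)$. For every $\varepsilon>0$ there are $c,C>0$ such that* (i) *and* (ii) *hold for all large $n$.*

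(i) *In stationarity, with probability at least $1-\exp(-cn^{1/(3d)})$, every vertex with $g(\hat x)>\ell+\varepsilon$ is blue and every vertex with $g(\hat x)<\ell-\varepsilon$ is red.*

(ii) *For every initial state and every $t\ge Cn^d$,*

$$P\big(|S_t\triangle\{x:g(\hat x)>\ell\}|>\varepsilon n^d\big)\le\exp(-cn^2/r_n).$$

(iii) *If $U\subset\Omega$ is compact and $\nabla g\ne0$ on $U\cap\{g=\ell\}$, then, in stationarity and for large $n$,*

$$E\,|(S\triangle S_*)\cap nU|\le C_U\,n^{d-1}\sqrt{r_n}.$$

The time in (ii) has the best possible order, because a round changes at most two vertices.

Theorem 3.1 contains Propp's conjecture. Suppose that $d=2$, that $\Omega$ is simply connected, and that $z_1,z_2\in\partial\Omega$. A conformal map $\Phi$ of $\Omega$ onto the unit disc extends to a homeomorphism of the closures. The weak formulation of the Neumann problem, with a mean zero measure as its source, is conformally invariant. Using the explicit Neumann function of the disc, and letting interior poles tend to $z_1$ and $z_2$, we find

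$$g(z)=\frac1\pi\log\left|\frac{\Phi(z)-\Phi(z_2)}{\Phi(z)-\Phi(z_1)}\right|+\text{const}.$$

The limiting interface is thus the preimage under $\Phi$ of a circular arc orthogonal to the unit circle. Here $\nabla g$ has no zeros, so (iii) applies to every compact $U\subset\Omega$.

Next consider the cylinder, with $\mu_1$ uniform on $\{x_d=1\}$ and $\mu_2$ uniform on $\{x_d=n\}$. Define the height of a vertex by $\eta(x)=x_d-\lceil k/n^{d-1}\rceil$. With $\eta^\pm=\max(\pm\eta,0)$, put

$$w^2(S)=\frac2{n^{d-1}}\Big(\sum_{x\in S}\eta^+(x)+\sum_{x\notin S}\eta^-(x)\Big).$$

If $S=\{\eta\le\xi\}$ for an integer-valued function $\xi$ of the first $d-1$ coordinates, then $w^2(S)$ is the average of $\xi(\xi+1)$. So $w^2$ is the mean square width of the interface, defined in a way that allows overhangs and islands.

THEOREM 3.2. *Consider stationary competitive erosion on the cylinder, with $k/n^d\to\alpha\in(0,1)$. For all large $n$,*

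$$c\log n\le E\,w^2(S)\le C\log n\quad\text{if }d=2,\qquad E\,w^2(S)\le C\quad\text{if }d\ge3.$$

Both theorems rest on the following result, which makes no geometric assumption.

THEOREM 3.3. *Consider competitive erosion on any finite connected graph, with any sources. Let $R\ge\max_{x,y}R_{xy}$ and $B\ge(|V|/\lambda_1)^{1/2}$.*

(i) *For every initial state and every $T\ge1$,*

$$\frac1T\sum_{t=0}^{T-1}E\,D(S_t)\le\frac R2+\frac{B^2}{2T}.$$

*In stationarity, $E\,D(S)\le R/2$.*

(ii) *Let $a,m>0$ satisfy $am\le2B\sqrt R$. For every initial state and every $t\ge8B^2/(am)$, and hence also in stationarity,*

$$P\big(\#\{x\in S_t\triangle S_*:|g(x)-\ell|\ge a\}>m\big)\le\frac{128B^2R}{a^2m^2}\exp\Big(-\frac{a^{3/2}m^2}{12BR}\Big).$$

The proofs take seven steps, which we first outline.

Step 1 derives the linear equation for the signed field. It gives an exact formula for the expected change of $\|\mathbf 1_S-\theta\|_*^2$, where $\theta$ is any fractional coloring with the right mass. The choice $\theta=\mathbf 1_{S_*}$ yields (1.1). In Step 2 we let $\theta$ be the nearest coloring with a small value of $D$. This gives exponential tails even when $g$ has flat pieces.

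Step 3 transfers these bounds to lattice domains. They control the number of misplaced vertices but do not exclude a few of them far from the interface. Step 4 shows that a walker is very unlikely to travel far through a sparse set of its own color, so such vertices are rarely created. Step 5 shows that they are removed at a polynomial rate whenever they are present. In stationarity the two rates must agree.

Finally, Steps 6 and 7 show that, on the two-dimensional cylinder, only a constant factor is lost in passing from the exact formula to (1.1).

PROOF OF THEOREM 3.3. *Step* 1. Condition on $S_0=S$. Let $\nu_1$ and $\nu_2$ be the laws of $X$ and $Y$, and put

$$h_1=h_{S,\mu_1},\qquad h_2=E\big[h_{V\setminus(S\cup\{X\}),\mu_2}\mid S\big].$$

By (2.2), both functions are nonnegative, $h_1$ vanishes off $S$, $h_2$ vanishes on $S$, and $\Delta h_i=\nu_i-\mu_i$. Since $\mathbf 1_{S_1}-\mathbf 1_S=\mathbf 1_X-\mathbf 1_Y$, the signed field $h_1-h_2$ satisfies

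$$E[\mathbf 1_{S_1}-\mathbf 1_S\mid S]=\nu_1-\nu_2=\Delta(h_1-h_2-g).\tag{3.1}$$

Let $\Theta$ be the set of $\theta\in[0,1]^V$ with $\sum_x\theta(x)=k$. Its diameter in $\|\cdot\|_*$ is at most $B$. We have $g\ge\ell$ on $S_*$ and $g\le\ell$ off $S_*$, and $\mathbf 1_{S_*}-\theta$ has sum zero. Therefore $D$ extends to the affine function

$$D(\theta)=\langle\mathbf 1_{S_*}-\theta,g\rangle=\sum_x|\mathbf 1_{S_*}(x)-\theta(x)|\,|g(x)-\ell|,\qquad\theta\in\Theta.$$

Fix $\theta\in\Theta$ and put $\zeta=\mathbf 1_S-\theta$, which has sum zero. By (2.1) and (3.1),

$$E\big[\|\zeta+\mathbf 1_X-\mathbf 1_Y\|_*^2\mid S\big]=\|\zeta\|_*^2+2\langle\zeta,g-h_1+h_2\rangle+E[R_{XY}\mid S].$$

Here $\langle\zeta,g\rangle=D(\theta)-D(S)$. On the support of $h_1$ we have $\zeta=1-\theta$, and on the support of $h_2$ we have $\zeta=-\theta$. Hence

$$\begin{aligned}&E\big[\|\mathbf 1_{S_1}-\theta\|_*^2\mid S\big]-\|\mathbf 1_S-\theta\|_*^2\\&\qquad=-2\big(D(S)-D(\theta)\big)-2H(S,\theta)+E[R_{XY}\mid S],\end{aligned}\tag{3.2}$$

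where

$$H(S,\theta)=\langle1-\theta,h_1\rangle+\langle\theta,h_2\rangle\ge0.$$

Take $\theta=\mathbf 1_{S_*}$, for which $D(\theta)=0$. Summing (3.2) over $T$ rounds proves the first assertion of (i). In stationarity the left side of (3.2) has mean zero, so

$$E\,D(S)+E\,H(S,\mathbf 1_{S_*})=\tfrac12E\,R_{XY}.\tag{3.3}$$

This proves the second assertion.

*Step* 2. Put $s=am/2$, so that $s\le B\sqrt R$. Let $\Theta_s=\{\theta\in\Theta:D(\theta)\le s\}$, and let $Z_t$ be the distance in $\|\cdot\|_*$ from $\mathbf 1_{S_t}$ to $\Theta_s$. Then $0\le Z_t\le B$ and $|Z_{t+1}-Z_t|\le\sqrt R$.

Suppose that $S_0=S$ and $Z_0>0$, so that $D(S)>s$. The point

$$\mathbf 1_{S_*}+\frac s{D(S)}(\mathbf 1_S-\mathbf 1_{S_*})$$

belongs to $\Theta_s$. Thus $Z_0\le(1-s/D(S))B$, which gives $D(S)-s\ge sZ_0/B$. Apply (3.2) with $\theta$ equal to the point of $\Theta_s$ nearest to $\mathbf 1_S$. We obtain

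$$E[Z_1^2\mid S]\le Z_0^2-2sZ_0/B+R.$$

By concavity of the square root,

$$E[Z_1\mid S]-Z_0\le-\frac sB+\frac R{2Z_0}\le-\frac s{2B}\qquad\text{if }Z_0\ge RB/s.\tag{3.4}$$

We turn this drift into an exponential moment, as in [12]. Set

$$\lambda=\frac s{2BR},\qquad\beta=\frac{s^2}{8B^2R}\le\frac18.$$

If $Z_0\ge RB/s$, then (3.4) and Hoeffding's lemma give

$$E[e^{\lambda(Z_1-Z_0)}\mid S]\le\exp\Big(-\frac{\lambda s}{2B}+\frac{\lambda^2R}2\Big)=e^{-\beta}.$$

If $Z_0<RB/s$, then $\lambda Z_1\le1/2+\lambda\sqrt R\le1$. Consequently $Ee^{\lambda Z_{t+1}}\le e^{-\beta}Ee^{\lambda Z_t}+e$. For $t\ge\lambda B/\beta=4B^2/s$, iteration yields

$$Ee^{\lambda Z_t}\le1+\frac e{1-e^{-\beta}}\le\frac4\beta.\tag{3.5}$$

It remains to relate $Z_t$ to the number of misplaced vertices. Let $f=[g-\ell]_a$. Truncation is nondecreasing and 1-Lipschitz, so

$$\mathcal E(f,f)\le\mathcal E(g,f)=\langle\mu_1-\mu_2,f\rangle\le2a.$$

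For $\theta\in\Theta_s$ we have $\langle\mathbf 1_{S_*}-\theta,f\rangle\le D(\theta)\le s$. Choosing $\theta$ nearest to $\mathbf 1_{S_t}$ and using (2.1), we get

$$\sum_{x\in S_t\triangle S_*}\min(|g(x)-\ell|,a)=\langle\mathbf 1_{S_*}-\mathbf 1_{S_t},f\rangle\le s+\sqrt{2a}\,Z_t.$$

On the event in (ii), the left side exceeds $am=2s$, so $Z_t>s/\sqrt{2a}$. By (3.5), this has probability at most

$$\frac4\beta\exp\Big(-\frac{\lambda s}{\sqrt{2a}}\Big)=\frac{128B^2R}{a^2m^2}\exp\Big(-\frac{a^{3/2}m^2}{8\sqrt2\,BR}\Big).$$

Since $8\sqrt2<12$, the proof is complete. □

PROOF OF THEOREM 3.1. *Step* 3. By (2.10), the empirical distribution of $n^{d-2}g_n$ converges to the distribution of $g$ under normalized Lebesgue measure on $\Omega$. The limiting distribution function is continuous and strictly increasing, so

$$n^{d-2}\ell_n\to\ell.\tag{3.6}$$

By Lemma 2.1, we can use Theorem 3.3 with $B=Cn^{(d+2)/2}$ and $R=Cr_n$. Fix $\varepsilon_0\in(0,1)$, and take $a=\varepsilon_0n^{2-d}$ and $m=\delta n^d$, where $n^{-1/2}\le\delta\le1$. The polynomial prefactor in Theorem 3.3(ii) can be absorbed into the exponential. Thus, for large $n$ and $t\ge Cn^d/(\varepsilon_0\delta)$,

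$$P\big(\#\{x\in S_t\triangle S_*:|g_n(x)-\ell_n|\ge a\}>\delta n^d\big)\le\exp(-c\delta^2n^2/r_n),\tag{3.7}$$

where $c$ depends on $\varepsilon_0$.

To prove (ii), we may assume $\varepsilon<1$. Choose $\varepsilon_0$ so small that $|\{|g-\ell|\le2\varepsilon_0\}|<\varepsilon/4$. For large $n$, at most $\varepsilon n^d/2$ vertices satisfy $|g(\hat x)-\ell|\le2\varepsilon_0$. At every other vertex, (2.10) and (3.6) show that $g_n(x)-\ell_n$ has the sign of $g(\hat x)-\ell$ and has modulus at least $a$. Now apply (3.7) with $\delta=\varepsilon/2$.

To prove (iii), cover $U\cap\{g=\ell\}$ by finitely many open cubes, with closures in $\Omega\setminus\{z_1,z_2\}$, on each of which some partial derivative of $g$ is bounded away from zero. By Lemma 2.2, along each lattice line in the corresponding direction, $g_n$ is monotone inside the rescaled cube, with increments of modulus at least $cn^{1-d}$. On the rest of $U$, the function $|g-\ell|$ is bounded away from zero. It follows that, for large $n$ and all $v\ge1$,

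$$\#\{x\in V_n\cap nU:|g_n(x)-\ell_n|\le vn^{1-d}\}\le Cvn^{d-1}.$$

(The bound is trivial if $v\ge cn$.) Therefore

$$|(S\triangle S_*)\cap nU|\le Cvn^{d-1}+v^{-1}n^{d-1}D(S).$$

Take $v=\sqrt{r_n}$ and use Theorem 3.3(i).

*Step* 4. From now on the process is stationary. Fix $\varepsilon_0\in(0,1)$, let $a=\varepsilon_0n^{2-d}$, and put

$$F=\{x:g_n(x)<\ell_n-3a\}.$$

We claim that, for large $n$,

$$P(\text{the blue walker visits }F\text{ at or before its stopping time})\le\exp(-cn^{1/(3d)}).\tag{3.8}$$

Let $A=\{x\in S:g_n(x)<\ell_n-a\}$. By (3.7) with $\delta=n^{-1/2}$, we have $|A|\le n^{d-1/2}$ except with probability $\exp(-cn/r_n)$. Condition on a state $S$ for which this bound holds.

By Lemma 2.2 and (3.6), the support of $\mu_{1,n}$ lies in $\{g_n>\ell_n\}$ for large $n$. Moreover, there is $b>0$ such that $[g_n-\ell_n]_{4a}$ differs by less than $a/4$ at any two vertices within distance $bn$ of each other.

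Suppose that the blue walker reaches $F$. Let $x$ be the first vertex on its path with $g_n(x)<\ell_n-2a$. Then $g_n(x)>\ell_n-9a/4$. The ball of radius $bn$ about $x$ is therefore contained in $\{g_n<\ell_n-a\}$ and is disjoint from $F$. Starting from $x$, the walker must leave this ball, and it must stay in $A$ until it does so.

To bound the probability of this event, run the walk in continuous time with generator $\Delta$. Put

$$\tau=C_0n^{2-1/d},\qquad J=\lceil n^{1/(3d)}\rceil.$$

If $C_0$ is large, (2.4) shows that the walk, from any starting point, is in $A$ at time $\tau$ with probability at most $C\tau^{-d/2}|A|\le1/2$. It therefore stays in $A$ until time $J\tau$ with probability at most $2^{-J}$. By Lemma 2.1, it leaves the ball by time $J\tau$ with probability at most

$$C\exp(-cbn/\sqrt{J\tau})\le C\exp(-c'n^{1/(3d)}).$$

The strong Markov property at the visit to $x$ now gives (3.8).

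Before it stops, the red walker visits only vertices outside $S$. The same argument therefore proves (3.8) for the red walker and the set $\{g_n>\ell_n+3a\}$.

*Step* 5. Let $F_0=\{g_n\le\ell_n-4a\}$, and suppose that $S$ contains a vertex $x\in F_0$. Compare the functions

$$f=\ell_n-3a-g_n\qquad\text{and}\qquad h=h_{F,\mu_{2,n}}.$$

On $F$ we have $-\Delta f=\mu_{2,n}-\mu_{1,n}\le\mu_{2,n}=-\Delta h$. Off $F$ we have $f\le0=h$. By the maximum principle, $h(x)\ge f(x)\ge a$.

By (2.3), a walk from $\mu_{2,n}$ visits $x$ before leaving $F$ with probability at least $a/R$. On this event the red walker stops in $F$, at $x$ or earlier. Hence

$$P(Y\in F)\ge\frac aR\,P(S\cap F_0\ne\varnothing).$$

In stationarity, $|S_t\cap F|$ has constant mean, so $P(Y\in F)=P(X\in F)$. By (3.8),

$$P(S\cap F_0\ne\varnothing)\le\frac Ra\exp(-cn^{1/(3d)}).$$

The same argument applies to red vertices in $\{g_n\ge\ell_n+4a\}$, since the blue walker cannot pass through a red vertex.

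The factor $R/a$ is at most polynomial in $n$. For large $n$, (2.10) and (3.6) show that $g(\hat x)<\ell-5\varepsilon_0$ implies $x\in F_0$, and likewise on the other side of the interface. Taking $\varepsilon_0\le\varepsilon/5$ proves (i). □

PROOF OF THEOREM 3.2. *Step* 6. On the cylinder we may take $g=-n^{1-d}\eta$. Then $\ell=0$ and $w^2=2D$. Both upper bounds follow from Theorem 3.3(i) and Lemma 2.1.

For the rest of the proof let $d=2$. In this step we show that the term discarded from (3.3) satisfies

$$E\,H(S,\mathbf 1_{S_*})\le C(1+E\,D(S)).\tag{3.9}$$

Since $\{\eta<0\}\subset S_*\subset\{\eta\le0\}$, we have

$$H(S,\mathbf 1_{S_*})\le\sum_{\eta(x)\ge0}h_1(x)+\sum_{\eta(x)\le0}h_2(x).$$

We treat the first sum. The second is handled in the same way, with $\eta$ replaced by $-\eta$ and $S$ by its complement.

Let $\eta_0$ be the height of the top row, and let $\psi=\eta^+(\eta^++1)/2$. The function $\Delta\psi$ equals $1$ on $\{0\le\eta<\eta_0\}$, equals $-\eta_0$ on the top row, and vanishes elsewhere. Pairing $\psi$ with $\Delta h_1=\nu_1-\mu_1$ gives

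$$\sum_{\eta(x)\ge0}h_1(x)=E[\psi(X)\mid S]+(\eta_0+1)\sum_{\eta(x)=\eta_0}h_1(x).\tag{3.10}$$

Step 4 applies to the cylinder if $4\varepsilon_0<\min(\alpha,1-\alpha)$. Indeed, it used only Lemma 2.1, Theorem 3.3, the location of the source and the modulus of continuity of the potential, which is now linear. The top row lies in $F$. By (2.3) and (3.8), the last term in (3.10) has expectation at most $Cn^2R\exp(-cn^{1/6})$, which tends to zero.

We bound the other term by a good-$\lambda$ inequality in the manner of [4]. Let $L$ range over the numbers $1,2,4,\dots$ that do not exceed $\eta_0$. Let $p(L)$ be the conditional probability, given $S$, that the blue walker visits height $L$ at or before its stopping time. Put

$$A_L=\{x\in S:L/2<\eta(x)<3L/2\}.$$

Suppose that $2L\le\eta_0$. Inside the strip $\{L/2<\eta<3L/2\}$, the height of the walk is a martingale with increments bounded by one. By Doob's inequality, a walk started at height $L$ leaves this strip within $\lfloor L^2/32\rfloor$ steps with probability at most $1/8$. If the blue walker does not leave this quickly after its first visit to height $L$, and goes on to reach height $2L$, then it makes at least $L^2/32$ visits to $A_L$ on the way.

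For a walk from $\mu_1$ that ignores the colors and is stopped at height $2L$, the function in (2.2) equals $(2L-\eta)^+/n$. Its expected number of visits to $A_L$ is therefore at most $8L|A_L|/n$. By Markov's inequality,

$$p(2L)\le\frac18p(L)+\frac{256|A_L|}{nL}.$$

Multiply by $4L^2$ and sum over $L$. The first term on the right contributes at most half of $\sum_LL^2p(L)$. Also, $\sum_LL|A_L|\le C\sum_{x\in S}\eta^+(x)\le CnD(S)$. Thus

$$\sum_LL^2p(L)\le C(1+D(S)).\tag{3.11}$$

Finally, $E[\psi(X)\mid S]\le E[\eta^+(X)^2\mid S]\le4\sum_LL^2p(L)$. Together with (3.10), this proves (3.9).

*Step* 7. In view of (3.3) and (3.9), it is enough to show that $E\,R_{XY}\ge c\log n$.

Choose a power of two $L$ with $n^{1/4}\le L<2n^{1/4}$. By (3.11) and the upper bound on $E\,D(S)$,

$$P(\eta(X)\ge L)\le CL^{-2}\log n\to0.$$

By the red version of (3.11), the probability that the red walker visits height $-L$ at or before its stopping time also tends to zero.

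The walk that drives the red walker is independent of $(S,X)$. If it ignores the colors and is stopped at height $-L$, the function in (2.2) equals $(\eta+L)^+/n$. Given $(S,X)$ with $\eta(X)<L$, its expected number of visits to the ball of radius $L$ about $X$ is therefore at most

$$4(2L+1)^2\cdot\frac{3L}n=O(n^{-1/4}).$$

Combining these three estimates, we see that $P(|X-Y|\le L)\to0$.

If $|x-y|>L$, the edge boundaries of the balls of radii $\rho=0,\dots,L$ about $x$ are disjoint cutsets separating $x$ from $y$. They have at most $C(\rho+1)$ edges each. The Nash-Williams inequality [15, Chapter 2] gives

$$R_{xy}\ge c\sum_{\rho=0}^L\frac1{\rho+1}\ge c'\log n.$$

Hence $E\,R_{XY}\ge c\log n$ for large $n$, and the lower bound follows. □
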